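\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\BB{\mathbb{B}}
\def\LL{\mathbb{L}}
\def\MM{\mathbb{M}}
\def\cO{\mathcal{O}}
\def\hO{\widehat{\mathcal{O}}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\ph{\varphi}
\def\lra{\longrightarrow}
\def\wh{\widehat}
\def\fil{{\rm Fil}}
\def\Hom{{\rm Hom}}
\def\Perf{{\rm Perf}}
\def\Cone{{\rm Cone}}
\def\Sp{{\rm Sp}\,}
\def\tr{{\rm tr}}
\def\pr{\noindent{\it Proof} : }

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remks}[thm]{Remarks}
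\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}

\title{Almost $C_p$-representations and vector bundles over a rigid analytic base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent Abstract: {\it Let $Z$ be a smooth rigid analytic space over a finite extension of $\Q_p$ which is projective, or affinoid, or more generally projective over an affinoid. A sheaf of $\Q_p$-vector spaces on the v-site of $Z$ is {\rm pseudo-geometric} if some extension of it by a $\Q_p$-local system is also an extension of $\hO^d$ by a $\Q_p$-local system. When $Z$ is a point, these sheaves are Fontaine's almost $C_p$-representations.

We prove that the cohomology sheaf of every vector bundle of slopes $\geq 0$, or of slopes $<0$, on the relative Fargues--Fontaine curve of $Z$ is pseudo-geometric. It follows that the triangulated category generated by the vector bundles is equivalent to the one generated by the local systems and $\hO$. This establishes, for vector bundles over such spaces, the generalisation of his theorem that Fontaine expected. We also show that every vector bundle becomes a modification of a local system after adding a constant bundle.}

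\section{Introduction}

\subsection{} Let $K$ be a finite extension of $\Q_p$, let $G_K$ be its absolute Galois group and $C_p$ the completion of its algebraic closure. In \cite{Fo18}, Fontaine described in Galois-theoretic terms the category $\cM(G_K)$ of $G_K$-equivariant coherent sheaves on the Fargues--Fontaine curve $X$. An object $\cF$ of degree $d$ with slopes $\geq 0$ is determined by $V=H^0(X,\cF)$, and $V$ is an {\it almost $C_p$-representation} in the sense of \cite{Fo03}. This means that there are exact sequences
$$0\lra U_-\lra\wh V\lra V\lra 0\ \ ,\ \ 0\lra U_+\lra \wh V\lra C_p^d\lra 0$$
in which $U_+$ and $U_-$ are finite dimensional. The whole category is thus built from ordinary $p$-adic representations and from the single object $C_p$.

Fontaine expected (\cite{Fo18}, \S 1.4) this picture to persist over a reasonable rigid analytic space $Z$, with sheaves on a big site in the place of Banach representations. The objects involved are now familiar. For every perfectoid space $S$ over $Z$ there is a curve $X_S$, and a {\it vector bundle on $X_Z$} is a compatible system $\cE$ of vector bundles on the $X_S$. These are the relative $(\ph,\Gamma)$-modules of Kedlaya and Liu, who proved that those of slope $0$ are the $\Q_p$-local systems on $Z$ \cite{KL}. In general the Harder--Narasimhan polygon of $\cE$ varies over $Z$. We write $\cH^i(\cE)$ for the v-sheaf associated with $S\mapsto H^i(X_S,\cE)$.

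The expectation has two halves. The first is that $\cE$ is determined by its cohomology. This is a local statement, proved by Le Bras over a geometric point \cite{LB} and by Ansch\"utz and Le Bras over any base \cite{AL}. The second is that this cohomology is built from local systems and from the completed structure sheaf $\hO$. Resolutions of this kind are known locally on a perfectoid base (\cite{KL}; \cite{FS}, \S II.3). Over $Z$ itself the question is global: one has to produce local systems on $Z$, although $Z$ may have no non-constant finite \'etale covering. This second half is the subject of the present paper.

\subsection{}\label{results} We say that a sheaf $\cV$ of $\Q_p$-vector spaces on the v-site $Z_v$ is {\it pseudo-geometric of dimension $d$} if there are exact sequences
$$0\lra \LL_-\lra\wh\cV\lra \cV\lra 0\ \ ,\ \ 0\lra \LL_+\lra \wh\cV\lra \hO^d\lra 0\leqno{(\ast)}$$
where $\LL_+$ and $\LL_-$ are $\Q_p$-local systems on $Z$. The name is the one proposed in \cite{Fo18}. We denote by $\cC(Z)$ the category of these sheaves.

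We set $\BB_n=\BB_{dR}^+/\fil^n$, so that $\BB_1=\hO$. The locally free $\BB_n$-modules of finite rank, or {\it $\BB_n$-local systems}, play the part of the torsion objects of $\cM(G_K)$. They have generalised Hodge--Tate weights, which a priori are functions on $Z$ (\S \ref{sen}).

\smallskip
{\it Throughout the paper, $Z$ is a connected smooth rigid space over $K$ which is a closed subspace of the product of a projective space and an affinoid.}

\begin{thA} i) Let $\cE$ be a vector bundle on $X_Z$. If all its slopes are $\geq 0$, then $\cH^0(\cE)$ is pseudo-geometric of dimension $\deg\cE$. If all its slopes are $<0$, then $\cH^1(\cE)$ is pseudo-geometric of dimension $-\deg\cE$.

ii) A $\BB_n$-local system is pseudo-geometric if and only if its weights are constant. This condition always holds if $n\geq 2$ or if $Z$ is projective.

iii) Let $D(X_Z)$ be the triangulated category of perfect complexes on $X_Z$ generated by the vector bundles. Let $D^{pg}(Z)$ be the triangulated subcategory of $D(Z_v,\Q_p)$ generated by the local systems and $\hO$. Cohomology is an equivalence
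$$D(X_Z)\lra D^{pg}(Z)\ .$$
\end{thA}

Theorem A is above all an existence theorem for local systems. The proof gives the following.

\begin{thB} i) Every vector bundle on $X_Z$ with slopes $\geq 0$ is a quotient of $\LL\otimes\cO$ for some local system $\LL$. Every $\BB_n$-local system with constant weights is a quotient of $\LL\otimes\BB_n$ for some local system $\LL$.

ii) For every vector bundle $\cE$ on $X_Z$ there are a vector bundle $\cP\in\cM(G_K)$ and a local system $\LL$ such that $\cE\oplus\cP$ is a modification of $\LL\otimes\cO$ at $\infty$.
\end{thB}

For instance, if $E$ is any algebraic vector bundle on a smooth projective variety, then $E\otimes\hO$ is a quotient of some $\LL\otimes\hO$. No condition of positivity or of semi-stability is needed. Here is another consequence.

\begin{thC} Assume that $Z$ is the generic fibre of a smooth projective $\cO_K$-scheme, and let $\cD$ be a convergent $F$-isocrystal on the special fibre. There are a $\ph$-module $D_0$ over $\Q_p$ and a local system $\LL$ on $Z$ such that $\LL\otimes\cO$ is a modification at $\infty$ of the vector bundle attached to $\cD\oplus D_0$. In particular $\LL$ is de Rham, and its stalk at each classical point $x$ is crystalline with $\ph$-module $(\cD\oplus D_0)_x$.
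\end{thC}

The prototype of our local systems is the one on $\PP^{n-1}$ which comes from the Gross--Hopkins period map (\cite{GH}, \cite{dJ}). It shows that $\cO_{\PP^{n-1}}(1)\otimes\hO$ is pseudo-geometric. Like this one, our local systems have in general no $\Z_p$-lattice.

\subsection{Contents}\

In \S 2 we recall what we need about families of Banach--Colmez spaces. We translate $(\ast)$ into a property of perfect complexes on $X_Z$, which we call being {\it almost free}.

In \S 3 we show that subobjects and quotients of almost free objects are almost free. The point is that all the Banach--Colmez subspaces of $C^m$ with given dimension and bounded height have a {\it common} complement, up to finite dimensional $\Q_p$-vector spaces (\S \ref{complement}). No linear subspace can be such a complement. Ours is a sum of stable bundles with rapidly decreasing slopes. Since it does not depend on the subspace, it can be used over any base.

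In \S 4 we show that a $\BB_n$-local system with constant weights is a subquotient of an object which comes from $K$. We use the $p$-adic Riemann--Hilbert functor to embed it into a sheaf of jets of an ample line bundle. This is where the geometric hypotheses on $Z$ are used.

In \S 5 we combine the two results and prove theorems A, B and C. Fontaine's theorem over $K$ is an input, used for the constant objects.

\subsection{A remark on the scope of the results}\

On an affinoid, the condition on the weights in theorem A, ii) is a real restriction, so the most literal extension of \cite{Fo18} to torsion sheaves is false. On $\PP^1$, the theorems become false if the local systems are required to have lattices (see \S \ref{examples}).

We do not prove that $D(X_Z)$ contains every perfect complex on $X_Z$. The decompletion theorem of \cite{ALRS} may be the right tool for this. We say nothing about proper spaces which are not projective, nor about other ground fields.

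\subsection{Conventions and notations}\

The objects of $Z_v$ are the affinoid perfectoid spaces over $Z$. A {\it local system} is a sheaf of $\Q_p$-modules which is locally free of finite rank, for the pro-\'etale topology or, equivalently, for the v-topology. A {\it point} of $Z$ is a morphism $z:{\rm Spa}(C,\cO_C)\to Z$ with $C$ complete and algebraically closed.

We fix a generator $t$ of $\Z_p(1)\subset B_{dR}^+$ and set $B_n=B_{dR}^+/t^n$. We set $K_s=K(\mu_{p^s})$, $K_\infty=\cup K_s$ and $\Gamma={\rm Gal}(K_\infty/K)$, and we denote by $\chi$ the cyclotomic character. Tate twists are written $U(j)$.

\section{Families of Banach--Colmez spaces}

\subsection{Perfect complexes on $X_Z$}\

For $S\in Z_v$, let $X_S$ be the Fargues--Fontaine curve over $S^\flat$. It contains $S$ as a Cartier divisor, denoted $\infty$. We set
$$\Perf(X_Z)=\varprojlim_{S\in Z_v}\Perf(X_S)$$
and denote by $\cO$ the unit object. Two vector bundles are {\it modifications} of each other if they are isomorphic outside $\infty$, meromorphically along $\infty$. Sending $V$ to $S\mapsto R\Gamma(X_S,V)$ defines an exact functor
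$$\tau:\Perf(X_Z)\lra D(Z_v,\Q_p)\ .$$
The {\it fibre} $V_z$ of $V$ at a point $z$ is an object of the bounded derived category of coherent sheaves on the curve $X_z$. The {\it slopes} of a vector bundle on $X_Z$ are the Harder--Narasimhan slopes of all its fibres.

We use the following known results.

\begin{prop}\label{known} i) Perfect complexes on the $X_S$ satisfy v-descent. Each of them is represented by a bounded complex of vector bundles {\rm (\cite{AL}, prop. 2.4 and 2.6)}.

ii) The functor $\tau$ is fully faithful, over $Z$ and over each point of $Z$ {\rm (\cite{AL}, \S 3)}.

iii) The functor $\LL\mapsto\LL\otimes\cO$ is an equivalence between local systems and vector bundles on $X_Z$ with trivial fibres, and $\tau(\LL\otimes\cO)=\LL$ {\rm (\cite{KL}; \cite{FS}, \S II.2)}.

iv) The degree of the fibres of a vector bundle $\cE$ on $X_S$ is locally constant on $S$. The slopes of $\cE(s\infty)$ are $\geq 0$ for $s\gg 0$ {\rm (\cite{FS}, th. II.2.6 and II.2.19)}.
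\end{prop}

As $Z$ is connected, every $V\in\Perf(X_Z)$ has a well defined rank and degree. As $Z$ is quasi-compact, the last assertion of iv) also holds over $Z$.

\begin{lemma}\label{bundle} If all the fibres of $V\in\Perf(X_Z)$ are vector bundles, then $V$ is a vector bundle.
\end{lemma}

\pr On an affinoid open subset ${\rm Spa}(B,B^+)$ of $X_S$, the object $V$ is a perfect complex of $B$-modules. Each maximal ideal of $B$ is the support of a point of rank one. Such a point lies in the image of $X_z$ for some point $z$ of $S$. Hence the derived fibre of $V$ at each maximal ideal is concentrated in degree $0$, and $V$ is a projective module. \qed

\subsection{The category $\cB_z$}\label{bz}\

Let $z$ be a point, with field $C$. Let $\cB_z$ be the category of complexes on $X_z$ which are isomorphic to $\cN[1]\oplus\cF$, where $\cN$ is a vector bundle with slopes $<0$ and $\cF$ is a coherent sheaf with slopes $\geq 0$ (torsion has slope $+\infty$). It is the heart of the $t$-structure attached to a torsion pair \cite{HRS}, hence an abelian category. By \cite{LB} it is the category of Banach--Colmez spaces over $C$.

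An object is {\it effective} if $\cN=0$, and {\it finite} if it is a trivial vector bundle. We write $C$ for the skyscraper sheaf of length one at $\infty$. The following facts result from the definition of this $t$-structure and from the classification of vector bundles \cite{FF}.

\begin{itemize}
\item[(a)] The degree is additive and $\geq 0$ on $\cB_z$. It vanishes exactly on the finite objects.
\item[(b)] Subobjects and extensions of effective objects are effective. A short sequence of effective objects is exact in $\cB_z$ if and only if it is an exact sequence of sheaves.
\item[(c)] Let $f$ be a morphism of effective objects, and let $\cF'$ and $\cF''$ be its kernel and cokernel as a map of sheaves. In $\cB_z$, the kernel of $f$ is the part $\cF'^{\geq 0}$ of slopes $\geq 0$ of $\cF'$, and the cokernel is isomorphic to $(\cF'/\cF'^{\geq 0})[1]\oplus\cF''$. In particular, for torsion sheaves, kernels and cokernels are the usual ones.
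\item[(d)] A coherent sheaf with slopes $>0$ has no non-zero map to a finite object.
\end{itemize}

A morphism of $\cB_z$ is {\it almost injective} if its kernel is finite. It is an {\it isogeny} if it is moreover an epimorphism. Both classes are stable under composition and base change. By (a), an epimorphism between objects of the same degree is an isogeny. By (b), the source of an almost injective map with effective target is effective.

\subsection{The category $\cB(Z)$}\

Let $\cB(Z)$ be the full subcategory of $\Perf(X_Z)$ formed by the $V$ such that $V_z\in\cB_z$ for every point $z$. We say that a morphism of $\cB(Z)$ is a {\it monomorphism}, an {\it epimorphism}, {\it almost injective}, or an {\it isogeny}, if it is so on every fibre.

If $f:V\to V'$ is an epimorphism, then $\ker f=\Cone(f)[-1]$ belongs to $\cB(Z)$ and its fibres are the $\ker f_z$. For any other morphism $V_1\to V'$ we can therefore form
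$$V\times_{V'}V_1=\ker(V\oplus V_1\to V')\ ,$$
whose fibres are the fibre products in $\cB_z$. By lemma \ref{bundle} and proposition \ref{known}, an object of $\cB(Z)$ of degree $0$ has the form $\LL\otimes\cO$. In particular, {\it the kernel of an isogeny is a local system}.

\subsection{Torsion objects and constant objects}\

By a {\it torsion module} we mean a sheaf $T$ of $\BB_{dR}^+$-modules on the pro-\'etale site of $Z$ which is locally a finite direct sum of sheaves $\BB_i$. To $\BB_i$ corresponds the perfect complex $\cO/\cO(-i\infty)$. On $X_S$ these complexes have the same homomorphisms as the modules $\BB_i(S)$, and no negative Ext groups. By descent, $T$ therefore defines an object of $\cB(Z)$, still denoted $T$.

The fibre $T_z$ is a $B_{dR}^+(C)$-module of finite length, obtained by base change from any chart on which $T$ is a sum of $\BB_i$'s. The sheaf $\tau(T)$ is $T$, extended to $Z_v$. If $\cE$ is a vector bundle, $\cE/\cE(-n\infty)$ is the object defined by a $\BB_n$-local system.

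By descent from $C_p$ to $K$ and pull-back to $Z$, each object of $\cM(G_K)$ defines an object of $\Perf(X_Z)$. Such objects and their morphisms are called {\it constant}. A constant object with slopes $\geq 0$ belongs to $\cB(Z)$. The object $B_n$ gives $\BB_n$, and a finite dimensional representation $U$ of $G_K$ gives a local system, still denoted $U$.

\subsection{Almost free objects}\

We say that $V\in\cB(Z)$ is {\it almost free} if there are two isogenies
$$V\longleftarrow\wh V\lra\hO^d$$
in $\cB(Z)$. We call such a diagram a {\it roof} for $V$. Necessarily $d=\deg V$.

\begin{prop}\label{dict} The functor $\tau$ is an equivalence between the almost free objects of $\cB(Z)$ and $\cC(Z)$.
\end{prop}

\pr Take a roof for $V$, and let $\LL_-\otimes\cO$ and $\LL_+\otimes\cO$ be the kernels of the left and right arrows. Then $\tau(\wh V)$ is an extension of $\hO^d$ by $\LL_+$, hence a sheaf. The map $\LL_-\to\tau(\wh V)$ is injective at each point $z$, because $H^{-1}(X_z,V_z)=0$. A section of $\LL_-$ which vanishes at each point is zero, so the map is injective. Its cokernel is $\tau(V)$, which gives $(\ast)$.

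Conversely, start from $(\ast)$. As $\tau$ is exact and fully faithful, $\wh\cV=\tau(\wh V)$ for an extension $\wh V$ of $\hO^d$ by $\LL_+\otimes\cO$, and $\cV=\tau(V)$ where $V$ is the cone of a map $\LL_-\otimes\cO\to\wh V$. At a point $z$, the kernel of this map in $\cB_z$ is finite and has no non-zero global section, so it is $0$. Hence $V\in\cB(Z)$ and $\wh V\to V$ is an isogeny. \qed\\

We need Fontaine's results in the following form.

\begin{prop}\label{fontaine} Every constant object $W$ with slopes $\geq 0$ has a roof consisting of constant objects and constant morphisms.
\end{prop}

\pr By \cite{Fo18}, th. A (which rests on \cite{Fo03}, th. 5.3), $H^0(X,W)$ is an almost $C_p$-representation. It therefore sits in two exact sequences as in \S 1.1. All their terms are effective, since effective almost $C_p$-representations are stable under extensions (\cite{Fo18}, \S 5.2). The equivalence of exact categories of \cite{Fo18}, \S 5.3 turns them into exact sequences of $\cM(G_K)$. \qed

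\section{Subobjects and quotients of almost free objects}

\subsection{The bundles $\cP_{d,n}$}\

Let $d\in\Z$ and $n\geq 1$. Let $D_{d,n}$ be the $\ph$-module over $\Q_p$ with basis $e_0,\ldots,e_{n-1}$ such that $\ph(e_j)=e_{j+1}$ for $j<n-1$ and $\ph(e_{n-1})=p^{-d}e_0$. Let $\cP_{d,n}\in\cM(G_K)$ be the associated vector bundle (\cite{Fo18}, \S 5.1). Its sections outside $\infty$ are $(B_{cris}\otimes D_{d,n})^{\ph=1}$ and its completion at $\infty$ is $\oplus_j B_{dR}^+e_j$. It has rank $n$ and degree $d$.

\begin{lemma}\label{cyclic} Let $a_0,\ldots,a_{n-1}\in\N$. The kernel of the projection
$$\cP_{d,n}\lra\bigoplus_j B_{a_j}e_j$$
is semi-stable of slope $(d-\sum a_j)/n$.
\end{lemma}

\pr The slope is clear. Let $\Q_{p^n}$ be the unramified extension of degree $n$ and $\sigma$ its Frobenius. The formula
$$\lambda\cdot\sum b_je_j=\sum\sigma^j(\lambda)b_je_j$$
defines an action of $\Q_{p^n}$ which commutes with $\ph$ and preserves the lattice $\oplus_j t^{a_j}B_{dR}^+e_j$. So $\Q_{p^n}$ acts on the kernel and preserves its Harder--Narasimhan filtration. Since $\Q_p$ is algebraically closed in the function field $\Q_p(X)$, the ring $\Q_p(X)\otimes\Q_{p^n}$ is a field. The generic fibre of the kernel has dimension one over this field, so the filtration has a single step. \qed\\

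In particular $\cP_{1,n}$ is semi-stable of slope $1/n$. For $1\leq m\leq n$, let
$$\theta_{n,m}:\cP_{1,n}\lra C_p^m$$
be the projection on the first $m$ coordinates of the fibre at $\infty$. Its kernel, as a map of sheaves, is semi-stable of slope $-(m-1)/n$. Thus $\theta_{n,1}$ is an isogeny.

We call {\it standard} a finite direct sum of bundles $\cP_{1,n}$. A standard bundle of degree $e$ has a constant isogeny onto $C_p^e$.

\subsection{A universal complement}\label{complement}\

\begin{prop}\label{universal} Let $m\geq d\geq 0$ and $h\geq 0$ be integers. There are a standard bundle $P$ of degree $m-d$ and a morphism $\theta:P\to C_p^m$ in $\cM(G_K)$ with the following property. For every point $z$, every $V\in\cB_z$ of degree $d$ and rank $\leq h$, and every almost injective map $f:V\to C^m$, the map
$$(f,\theta):V\oplus P_z\lra C^m$$
is an isogeny.
\end{prop}

\begin{lemma}\label{step} Let $f:V\to C^m$ be as in the proposition, with $d<m$, and let $n=m(h+1)$. Then $(f,\theta_{n,m}):V\oplus\cP_{1,n}\to C^m$ is almost injective.
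\end{lemma}

\noindent{\it The proposition follows from the lemma}: We argue by induction on $m-d$. If $d=m$ we take $P=0$. Indeed, the cokernel of $f$ has degree $0$, so it is a finite quotient of $C^m$, and it vanishes by (d).

If $d<m$, let $(P',\theta')$ be a solution for the integers $m$, $d+1$ and $h+n$. By the lemma, $P=\cP_{1,n}\oplus P'$ and $\theta=(\theta_{n,m},\theta')$ have the required property. \qed\\

\noindent{\it Proof of the lemma}: Let $Q$ be the cokernel of $f$ in $\cB_z$. It has degree $m-d>0$, so $Q\neq 0$. The object $V$ is effective, and (c) shows that
$$Q\simeq\cN'[1]\oplus T\ ,$$
where $T$ is a torsion sheaf and $\cN'$ is a vector bundle of rank $\leq h$ with slopes $<0$. A slope of $\cN'$ is a negative rational number with denominator $\leq h$, hence is $\leq -1/h$.

Let $g:\cP_{1,n}\to Q$ be the composite of $\theta_{n,m}$ and the projection $C^m\to Q$. We claim that $g\neq 0$. Otherwise the projection would factor through the cone of $\theta_{n,m}$. This cone is $\cN[1]$, where $\cN$ is semi-stable of slope $-(m-1)/n$. As $n>(m-1)h$, this slope is greater than all the slopes of $\cN'$. Therefore
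$$\Hom(\cN[1],Q)=\Hom(\cN,\cN')=0\ .$$
The epimorphism $C^m\to Q$ would then be zero, which is absurd.

By (d), the image of $g$ is not finite. It therefore has degree $1$, and $\ker g$ is finite. Finally, the kernel of $(f,\theta_{n,m})$ is an extension of $\ker g$ by $\ker f$, so it is finite. \qed

\subsection{Stability of almost free objects}\

\begin{thm}\label{stable} Let $T\in\cB(Z)$ be almost free.

i) If $f:V\to T$ is almost injective, then $V$ is almost free. Moreover there is a morphism $g:Y\to T$ of $\cB(Z)$ such that $(f,g):V\oplus Y\to T$ is an isogeny and $Y$ has an isogeny onto a standard bundle.

ii) If $T$ is constant, one can take for $Y$ a constant vector bundle.

iii) If $T\to T'$ is an epimorphism, then $T'$ is almost free. Moreover there is a morphism $Y\to T$ such that the composite $Y\to T'$ is an isogeny.
\end{thm}

\pr i) Choose a roof $T\leftarrow\wh T\to\hO^m$ and set $\wh V=V\times_T\wh T$. The map $\wh V\to V$ is an isogeny and the composite $\wh V\to\wh T\to\hO^m$ is almost injective. Apply proposition \ref{universal} with the degree and the rank of $\wh V$. We get a standard bundle $P$ and a constant map $P\to\hO^m$ such that
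$$\wh V\oplus P\lra\hO^m\leqno{(1)}$$
is an isogeny. In particular $P\to\hO^m$ is almost injective. A second application of the proposition gives a standard bundle $P'$ and an isogeny
$$P\oplus P'\lra\hO^m\ .\leqno{(2)}$$

Let $V_1$ be the kernel of the epimorphism $\wh V\oplus P\oplus P'\to\hO^m$. The projection $V_1\to\wh V$ is a base change of (2), and the projection $V_1\to P'$ is a base change of (1). Both are therefore isogenies. Since $P'$ has an isogeny onto a power of $\hO$, we have obtained a roof for $V$.

Now set
$$Y=P\times_{\hO^m}\wh T\leqno{(3)}$$
and let $g$ be the composite $Y\to\wh T\to T$. The map $Y\to P$ is an isogeny. On each fibre, the image of $\wh V\oplus Y\to\wh T$ contains the kernel of $\wh T\to\hO^m$, and it maps onto $\hO^m$ by (1). So this map is an epimorphism, and hence so is $V\oplus Y\to T$. Both sides have degree $m$, so the latter is an isogeny.

ii) Take the roof of $T$ to be constant (prop. \ref{fontaine}). Then (3) is constant. It is an extension of $P$ by a local system, hence a vector bundle.

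iii) Apply i) to the kernel $V$ of $T\to T'$. As $V\oplus Y\to T$ is an epimorphism, so is $Y\to T'$. We have $\deg Y=\deg T-\deg V=\deg T'$, so this map is an isogeny. Since $Y$ has an isogeny onto a standard bundle, it provides a roof for $T'$. \qed

\section{$\BB_n$-local systems and jets}

\subsection{The sheaves $J_r$ and $\cR_n$}\label{jets}\

We use the filtered period sheaves $\cO\BB_{dR}^+$ and $\cO\BB_{dR}=\cO\BB_{dR}^+[1/t]$ on the pro-\'etale site of $Z$, with their connection $\nabla$ (\cite{Sch}, \S 6). An affinoid open subset $\Sp A$ of $Z$ is {\it small} if it has a map to a torus, with coordinates $T_1,\ldots,T_e$, which is a composite of rational embeddings and finite \'etale maps. After extracting all $p$-power roots of unity and of the $T_i$, one has (\cite{Sch}, prop. 6.10)
$$\cO\BB_{dR}^+=\BB_{dR}^+[[u_1,\ldots,u_e]]\ \ ,\ \ u_i=T_i-[T_i^\flat]\ \ ,\ \ \fil^r=(t,u_1,\ldots,u_e)^r\ .\leqno{(4)}$$

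For $r\geq 1$ and for a vector bundle $E$ on $Z$, we set
$$J_r=\cO\BB_{dR}^+/\fil^r\ \ ,\ \ J_r(E)=E\otimes_{\cO_Z}J_r\ .$$
This is Grothendieck's construction of jets, transposed to the de Rham period sheaf. By (4), $J_r$ is locally $\oplus_{|\alpha|<r}\BB_{r-|\alpha|}u^\alpha$, so $J_r(E)$ is a torsion module.

For $n\geq 1$, we set
$$\cR_n=\fil^0\cO\BB_{dR}/\fil^n\cO\BB_{dR}\ .$$
Locally this is the polynomial ring $\BB_n[y_1,\ldots,y_e]$, where $y_i=u_i/t$. It is the increasing union of the images $\cR_{n,j}$ of the sheaves $t^{-j}\fil^j\cO\BB_{dR}^+$, and
$$\cR_{n,j}\simeq(\fil^j\cO\BB_{dR}^+/\fil^{j+n}\cO\BB_{dR}^+)(-j)\ \subset\ J_{j+n}(-j)\ .\leqno{(5)}$$
Looking at each monomial in (4), we see that $\cR_{n,j}$ is a torsion module and that the inclusion (5) is injective on every fibre.

An affinoid is a closed subspace of a polydisc. Using the Segre embedding, we thus get an immersion of $Z$ into a projective space $\PP^N$, such that the pull-back $\cA$ of $\cO(1)$ is ample relative to the affinoid base of $Z$. By rigid GAGA \cite{Ko} and Serre's theorem, if $E$ is a coherent sheaf on $Z$, then $E\otimes\cA^a$ is generated by finitely many global sections for $a\gg 0$.

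\begin{prop}\label{jetgen} If $a\geq r-1$, there is an epimorphism $\BB_r^M\to J_r(\cA^a)$ for some $M\in\N$.
\end{prop}

\pr The monomials of degree $a$ in the coordinates $x_0,\ldots,x_N$ are global sections of $J_r(\cA^a)$. They define a map $\BB_r^M\to J_r(\cA^a)$, and we check that it is surjective at a point $z$.

We may assume that $x_0(z)\neq 0$. Set $f_k=x_k/x_0$. In the local ring $J_{r,z}=B_{dR}^+(C)[[u]]/(t,u)^r$ we have
$$f_k\equiv b_k+\sum_i\frac{\partial f_k}{\partial T_i}(z)\,u_i\ \ \ {\rm mod}\ (t,u)^2$$
for some $b_k\in B_{dR}^+(C)$. As $Z\to\PP^N$ is an immersion, the $df_k$ span the cotangent space at $z$. Hence $t$ and the $f_k-b_k$ generate the maximal ideal of $J_{r,z}$. The $r$-th power of this ideal is zero, so $J_{r,z}$ is spanned over $B_{dR}^+(C)$ by the monomials of degree $\leq r-1$ in the $f_k$. \qed

\subsection{Sen theory and weights}\label{sen}\

Let $\MM$ be a $\BB_n$-local system and let $\Sp A$ be small. The group $\Gamma$ acts $A$-linearly on the sections of $\MM\otimes_{\BB_n}\cR_n$ over the pro-\'etale covering $(\Sp A)_{K_\infty}$. Let $D(\MM)(A)$ be the union of the $\Gamma$-stable finitely generated sub-$A$-modules of this module of sections.

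The next statement combines two known results. One is the $p$-adic Riemann--Hilbert correspondence, due to Liu and Zhu for $\Q_p$-local systems (\cite{LZ}, \S\S 2--3) and extended to all $\MM$ in \cite{MW} (for $n=1$) and \cite{GMW}. The other is the decompletion theory of Sen and Fontaine with coefficients in $A$ (\cite{Sh}, \S 2).

\begin{prop}\label{rh} i) The module $D(\MM)(A)$ is finite projective over $A\otimes_KK_\infty[t]/t^n$, and its formation commutes with restriction to smaller small affinoids. These modules thus define a sheaf $D(\MM)$ on $Z$.

ii) Over $Z_{K_\infty}$, the natural map
$$D(\MM)\otimes_{\cO_Z\otimes K_\infty[t]/t^n}\cR_n\lra\MM\otimes_{\BB_n}\cR_n$$
is an isomorphism. The functor $D$ is exact and commutes with duals and with reduction modulo powers of $t$.

iii) There is an $\cO_Z\otimes K_\infty$-linear endomorphism $\Theta$ of $D(\MM)$, commuting with $\Gamma$, with the following property. It preserves each $\Gamma$-stable finitely generated sub-$A$-module of $D(\MM)(A)$, and on such a module $\gamma=\exp(\log\chi(\gamma)\cdot\Theta)$ for all $\gamma$ close enough to $1$.
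\end{prop}

The {\it weights} of $\MM$ are the eigenvalues of $\Theta$ on $D(\MM)/t$. We say that they are {\it constant} if $\Theta$ is killed on $D(\MM)/t$ by a non-zero polynomial with coefficients in $\Q_p$. This amounts to asking that its characteristic polynomial have locally constant coefficients. The condition passes to duals and to quotients. Since $\Theta(tx)=t(\Theta+1)(x)$, it implies that $\Theta$ is killed by a non-zero polynomial on all of $D(\MM)$.

For the reduction of a $\Q_p$-local system, the next proposition is the main theorem of Shimizu \cite{Sh}. We give a variant of his argument, which only uses a lifting modulo $t^2$.

\begin{prop}\label{constant} If $Z$ is projective, or if $n\geq 2$, the weights of $\MM$ are constant.
\end{prop}

\pr The coefficients of the characteristic polynomial are global functions on some $Z_{K_s}$. This settles the projective case.

For the other case we may assume that $n=2$ and that $Z=\Sp A$ is small and connected. Let $\partial$ be one of the derivations $\partial/\partial T_i$. The operator $\delta=t\nabla_\partial$ acts on $\MM\otimes\cR_2$ over $Z_{K_\infty}$. It satisfies
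$$\delta(fx)=t\,\partial(f)x+f\delta(x)\ \ ,\ \ \gamma\delta=\chi(\gamma)\delta\gamma\ .$$
Hence it preserves $D(\MM)$, and $[\Theta,\delta]=\delta$.

Let $F$ be an algebraic closure of the fraction field of $A$, to which $\partial$ extends uniquely. Extend scalars along any $A$-algebra map $A\otimes K_\infty\to F$, and choose a basis over $F[t]/t^2$. We can write
$$\Theta=t\frac{d}{dt}+\Theta_0+t\Theta_1\ \ ,\ \ \delta=t\partial+N_0+tN_1$$
with matrices $\Theta_0,\Theta_1,N_0,N_1$ over $F$. The relation $[\Theta,\delta]=\delta$ becomes
$$[\Theta_0,N_0]=N_0\ \ ,\ \ \partial\Theta_0=[\Theta_0,N_1]+[\Theta_1,N_0]\ .$$

Let $\lambda$ be an eigenvalue of $\Theta_0$. Let $\epsilon$ be the spectral projector of $\Theta_0$ for the eigenvalues in $\lambda+\Z$. It commutes with $\Theta_0$, and with $N_0$ by the first relation. The second relation then gives $\tr(\epsilon\,\partial\Theta_0)=0$. On the other hand, $\partial\epsilon$ maps the image of $\epsilon$ into its kernel and conversely, so $\tr(\partial\epsilon\cdot\Theta_0)=0$. Therefore
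$${\rm rank}(\epsilon)\,\partial\lambda=\partial\,\tr(\epsilon\Theta_0)=0\ .$$
The coefficients of the characteristic polynomial are thus killed by all the $\partial/\partial T_i$, so they are locally constant. \qed

\subsection{Embedding into jets}\

\begin{thm}\label{embed} Let $\MM$ be a $\BB_n$-local system with constant weights. There are a finite dimensional $\Q_p$-representation $U$ of $\Gamma$, integers $r\geq 1$ and $a\geq r-1$, and a monomorphism
$$\MM\lra U\otimes_{\Q_p}J_r(\cA^a)\ .$$
\end{thm}

\pr Set $D=D(\MM^\vee)$. The proof has three steps.\\

a) {\it Construction of $U$.} As $Z$ is quasi-compact and separated, $D=D'\otimes_{K_s}K_\infty$ for some $s$ and some vector bundle $D'$ on $Z_{K_s}$. On each member of a finite covering by small affinoids, the $\Gamma$-translates of a set of generators of $D'$ span a finitely generated module. After increasing $s$, we may therefore assume that $D'$ is stable under $\Gamma$.

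We view $D'$ as a coherent $\cO_Z$-module. The weights being constant, the algebra $\Q_p[\Theta]$ of endomorphisms of $D'$ is finite dimensional. By proposition \ref{rh}, iii), an open subgroup of $\Gamma$ acts on $D'$ continuously through this algebra.

Choose $a$ such that $D'\otimes\cA^a$ is generated by finitely many global sections. By what precedes, these sections lie in a finite dimensional $\Q_p$-subspace
$$U'\subset H^0(Z,D'\otimes\cA^a)$$
which is stable under $\Gamma$ and on which $\Gamma$ acts continuously.\\

b) {\it Construction of the map.} The elements of $U'$ are $\BB_n$-linear maps $\MM\to\cA^a\otimes\cR_n$ over $Z_{K_\infty}$. By quasi-compactness they all take values in $\cA^a\otimes\cR_{n,j}$ for some $j$. Evaluation gives a map
$$\iota:\MM\lra U'^\vee\otimes\cA^a\otimes\cR_{n,j}$$
over $Z_{K_\infty}$. It is $\Gamma$-equivariant, so it descends to $Z$. Composing it with (5), we get a map $\MM\to U\otimes J_r(\cA^a)$, with $U=U'^\vee(-j)$ and $r=j+n$.\\

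c) {\it Injectivity.} Since (5) is injective on fibres, it is enough to show that $\iota_z$ is injective for each point $z$. By proposition \ref{rh}, ii), the space $U'$ generates the $\cR_n$-module $\MM^\vee\otimes\cA^a\otimes\cR_n$. Lift $z$ to an affinoid perfectoid chart $S$ on which (4) holds and on which $\MM$ and $\cA$ are free. If $S$ is small enough, $\iota$ is given by a matrix with entries in $\BB_n(S)[y]$ which has a left inverse over this ring. It still has one over $(B_{dR}^+(C)/t^n)[y]$, so $\iota_z$ is injective.

Finally, for $a'\geq a$, the monomials of degree $a'-a$ define a locally split injection of $\cA^a$ into a sum of copies of $\cA^{a'}$. Replacing $U$ by a sum of copies of itself, we can therefore increase $a$ without changing $r$. \qed

\section{From vector bundles to local systems}

\subsection{The main result}\

\begin{thm}\label{main} The following objects of $\cB(Z)$ are almost free:

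i) the $\BB_n$-local systems with constant weights,

ii) the vector bundles with slopes $\geq 0$,

iii) the objects $\cE[1]$, where $\cE$ is a vector bundle with slopes $<0$.
\end{thm}

\pr i) Theorem \ref{embed} and proposition \ref{jetgen} give a monomorphism and an epimorphism
$$\MM\lra T=U\otimes J_r(\cA^a)\longleftarrow W=U\otimes\BB_r^M\ .\leqno{(6)}$$
The object $W$ is constant, so it is almost free (prop. \ref{fontaine}). By theorem \ref{stable}, $T$ is almost free, and then so is $\MM$.

ii) Choose $n\geq 2$ with $n>\deg\cE$. The slopes of $\cE$ lie between $0$ and $\deg\cE$, so those of $\cE(-n\infty)$ are $<0$. By \S \ref{bz} (c), the map
$$\cE\lra\cE/\cE(-n\infty)\leqno{(7)}$$
is a monomorphism of $\cB(Z)$. Its target has constant weights (prop. \ref{constant}). We conclude by i) and theorem \ref{stable}, i).

iii) Choose $n\geq 2$ such that $\cE(n\infty)$ has slopes $\geq 0$. The three terms of the triangle
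$$\cE(n\infty)\lra\cE(n\infty)/\cE\lra\cE[1]$$
belong to $\cB(Z)$, so the second map is an epimorphism. We conclude by proposition \ref{constant}, by i) and by theorem \ref{stable}, iii). \qed

\begin{prop}\label{quotient} Let $V$ be a vector bundle with slopes $\geq 0$ or a torsion module. If $V$ is almost free, there are a local system $\LL$ and a map $\LL\otimes\cO\to V$ which is surjective as a map of sheaves on each $X_S$.
\end{prop}

\pr Choose a roof $V\leftarrow\wh V\to\hO^d$. Form $V_1=\wh V\times_{\hO^d}\cO^d$, using the restriction map $\cO^d\to\hO^d$. The map $V_1\to\cO^d$ is an isogeny, so $V_1$ has degree $0$, and $V_1=\LL\otimes\cO$.

At a point $z$, the sheaves $V_{1,z}$ and $\wh V_z$ are extensions of $\cO^d$ and of $C^d$ by the same sheaf. Hence $V_{1,z}\to\wh V_z$ is a surjection of sheaves. So is $\wh V_z\to V_z$, by \S \ref{bz} (b). The map $\LL\otimes\cO\to V$ is thus surjective on all fibres, and Nakayama's lemma concludes the proof. \qed\\

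\noindent{\it Proof of theorem A, i) and ii), and of theorem B, i)}: Theorem \ref{main} and proposition \ref{dict} give A, i) and the ``if'' part of A, ii). Together with proposition \ref{quotient}, theorem \ref{main} gives B, i).

Conversely, let $\MM$ be a pseudo-geometric $\BB_n$-local system. It is almost free, by proposition \ref{dict} and the full faithfulness of $\tau$. By proposition \ref{quotient}, $\MM\otimes_{\BB_n}\hO$ is then a quotient of some $\LL\otimes\hO$. The weights of the latter are those of $\LL\otimes\BB_2$, which are constant. So the weights of $\MM$ are constant. The last assertion of A, ii) is proposition \ref{constant}. \qed

\subsection{The equivalences of categories}\

\begin{cor} The functor $\cH^0$ is an equivalence between the vector bundles on $X_Z$ with slopes $\geq 0$ and the objects of $\cC(Z)$ whose restriction to every point $z$ is $\cH^0$ of such a bundle on $X_z$. The same holds for $\cH^1$ and the vector bundles with slopes $<0$.
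\end{cor}

\pr The functor takes values in $\cC(Z)$ by theorem A, i), and it is fully faithful because $\tau$ is. An object of the target is $\tau(V)$ for some $V\in\cB(Z)$ (prop. \ref{dict}). As $\tau$ is fully faithful over each point, all the fibres of $V$ (resp. of $V[-1]$) are vector bundles. We conclude by lemma \ref{bundle}. \qed\\

\noindent{\it Proof of theorem A, iii)}: As $\tau$ is exact and fully faithful, it is enough to show that $D(X_Z)$ is the triangulated subcategory $D'$ generated by the $\LL\otimes\cO$ and $\hO$. We have $D'\subset D(X_Z)$, because $\hO$ is the cone of $\cO(-\infty)\to\cO$.

Every almost free object belongs to $D'$. If $\cE$ is any vector bundle and $n$ is large, then $\cE(n\infty)$ and $\cE(n\infty)/\cE$ are almost free (th. \ref{main} and prop. \ref{constant}). Hence $\cE\in D'$. \qed\\

Over $K$, every short exact sequence of almost $C_p$-representations almost splits \cite{Fo03}. This also extends.

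\begin{cor} Let $0\to V'\to V\to V''\to 0$ be an exact sequence of vector bundles with slopes $\geq 0$, or of $\BB_n$-local systems with constant weights. Then the extension $\tau(V)$ is the push-out, along a map $\LL\to\tau(V')$, of an extension of $\tau(V'')$ by a local system $\LL$.
\end{cor}

\pr The object $V$ is almost free. Theorem \ref{stable}, iii) gives a map $Y\to V$ such that $Y\to V''$ is an isogeny. Let $\LL\otimes\cO$ be the kernel of this isogeny. The required extension is $\tau(Y)$. \qed

\subsection{Stable trivialisation}\label{triv}\

\noindent{\it Proof of theorem B, ii)}: Replacing $\cE$ by $\cE(s\infty)$, we may assume that its slopes are $\geq 0$. From (7) and (6) we get a monomorphism and an epimorphism
$$\cE\lra T\longleftarrow W\ ,\leqno{(8)}$$
where $T$ and $W$ are torsion modules and $W$ is constant.

Set $\cE_1=\cE\times_TW$. The map $\cE_1\to W$ is a monomorphism. By theorem \ref{stable}, ii), there is a constant vector bundle $\cP$ with a map to $W$ such that $\cE_1\oplus\cP\to W$ is an isogeny. The induced map $\cE\oplus\cP\to T$ is then an epimorphism. As
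$$\deg\cP=\deg W-\deg\cE_1=\deg T-\deg\cE\ ,$$
it is an isogeny. Its kernel is a local system, and we obtain an exact sequence
$$0\lra\LL\otimes\cO\lra\cE\oplus\cP\lra T\lra 0\ .$$
Since $T$ is killed by a power of the ideal of $\infty$, this is a modification. \qed

\subsection{$F$-isocrystals}\

Let $Z$ and $\cD$ be as in theorem C, and let $(E,\nabla)$ be the vector bundle with connection on $Z$ defined by $\cD$. Evaluating $\cD$ on the crystalline period ring of each $S\in Z_v$ gives a $\ph$-module, hence a vector bundle $\cE(\cD)$ on $X_Z$. Its completion $\MM_0$ along $\infty$ satisfies
$$\MM_0\otimes_{\BB_{dR}^+}\cO\BB_{dR}^+\simeq E\otimes_{\cO_Z}\cO\BB_{dR}^+\leqno{(9)}$$
compatibly with the connections (\cite{GR}, \S 2; \cite{Sch}, th. 7.2).\\

\noindent{\it Proof of theorem C}: Dividing the Frobenius of $\cD$ by $p^s$ tensors $\cE(\cD)$ with $\cP_{s,1}$, which is a modification of $\Q_p(s)\otimes\cO$. The statement is insensitive to this operation. So we may assume that $\cE=\cE(\cD)$ has slopes $\geq 0$.

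Choose $n>\deg\cE$. For $a\gg 0$, the bundle $E^\vee\otimes\cA^a$ is generated by its global sections, so there is a locally split injection of $E$ into a sum of $b$ copies of $\cA^a$. The map $\BB_n\to J_n$ is also locally split. Using (9), we get monomorphisms
$$\cE\lra\MM_0\otimes\BB_n\lra\MM_0\otimes J_n=J_n(E)\lra J_n(\cA^a)^b\ .$$
By proposition \ref{jetgen}, we thus have a diagram (8) in which $W$ is a sum of copies of $\BB_n$.

Lemma \ref{cyclic} gives an explicit constant roof for $\BB_n$, namely
$$B_ne_0\longleftarrow\cP_{n,n+1}\lra\bigoplus_{j=1}^nC_pe_j\ .$$
We run the proof of \S \ref{triv} with a sum of copies of this roof. Formula (3) shows that $\cP$ is a modification of the direct sum of a standard bundle and of copies of $\cP_{n,n+1}$. This direct sum is the bundle attached to a $\ph$-module $D_0$ over $\Q_p$, which proves the first assertion.

Completing along $\infty$ and inverting $t$, we deduce from (9) a horizontal isomorphism
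$$\LL\otimes\cO\BB_{dR}\simeq\big(E\oplus(D_0\otimes\cO_Z)\big)\otimes\cO\BB_{dR}\ ,$$
so $\LL$ is de Rham. Restricting to a classical point $x$ and to the complement of $\infty$, we get an equivariant isomorphism
$$B_e\otimes\LL_x\simeq\big(B_{cris}\otimes(\cD\oplus D_0)_x\big)^{\ph=1}\ ,$$
where $B_e=B_{cris}^{\ph=1}$. Hence $\LL_x$ is crystalline, with the announced $\ph$-module. \qed

\subsection{Two examples}\label{examples}\

\begin{remks} {\rm i) Let $Z=\Sp K\langle x\rangle$ be the closed unit disc. The cocycle $\gamma\mapsto\exp(x\log\chi(\gamma))$ defines a $\BB_1$-local system of rank one whose weight is $x$. By theorem A, ii), it is not pseudo-geometric. Yet it is locally isomorphic to $\hO$, and all its stalks at classical points are almost $C_p$-representations.

ii) Let $Z=\PP^1$. By theorem B, the sheaf $\cO_Z(-1)\otimes\hO$ is a quotient of some $\LL\otimes\hO$. A local system on $\PP^1$ which has a $\Z_p$-lattice becomes constant over $C_p$, and $\cO_Z(-1)\otimes\hO$ has no non-zero section over $\PP^1_{C_p}$. So $\LL$ cannot have a lattice.}
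\end{remks}

\end{document}
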